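\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremI}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ran}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}

\title{Bounded harmonic functions and path intersections\\ of planar random walks in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nearest-neighbor random walks in an elliptic random environment on $\Z^2$, without assuming reversibility, symmetry, ballisticity or uniform ellipticity. First, in any stationary environment, we show that among three independent walks two have infinitely many sites in common, and that the bounded harmonic functions form a space of dimension at most two. Both bounds are attained. Second, in an i.i.d.\ environment, we prove that any two independent walks have infinitely many sites in common and that every bounded harmonic function is constant. This settles the Liouville problem for i.i.d.\ planar environments. It also extends the zero--one law of Zerner and Merkl (2001) from directional transience to every event invariant under time shifts and translations. The proofs adapt a planar trifurcation count of Garcia-Sanchez (2026) to the forest produced by Wilson's algorithm, and combine it with a universal lower bound on the probability that two independent planar paths cross.
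\end{abstract}

\noindent\textbf{MSC2020:} 60K37, 60J45, 60D05.\\
\textbf{Keywords:} random environment, Liouville property, zero--one law, random forests, planar topology.

\section{Introduction}

Consider a \emph{random environment} $\omega=(\omega_x)_{x\in\Z^2}$ with law $\P$, where each $\omega_x$ is a probability vector on $\{\pm e_1,\pm e_2\}$. A \emph{walk in $\omega$} is the Markov chain $X=(X_n)_{n\geq0}$ that jumps from $y$ to $y+e$ with probability $\omega_y(e)$. Its law when started at $x$ is denoted $P^x_\omega$, and $P^x:=\E[P^x_\omega]$ is the \emph{annealed law}. We write $\Ran(X)$ for the set of sites visited by $X$, and say that two paths $X,Y$ \emph{meet infinitely often} if $\Ran(X)\cap\Ran(Y)$ is infinite. The $\ell^1$ norm is denoted $|\cdot|$, and $\dist$ is the associated distance.

A function $h:\Z^2\to\R$ is \emph{harmonic} if $h(x)=\sum_e\omega_x(e)h(x+e)$ for all $x$. Let $\mathcal H(\omega)$ be the space of bounded harmonic functions. The environment has the \emph{Liouville property} if this space contains only the constants. A measurable set $A$ of paths is an \emph{invariant event} if $(X_n)_{n\geq0}\in A\iff(X_{n+1})_{n\geq0}\in A$. The function $x\mapsto P^x_\omega(A)$ is then harmonic, and the Liouville property says that all invariant events are trivial under $P^x_\omega$.

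A basic question is whether i.i.d.\ environments have the Liouville property. It contains the problem of Kalikow~\cite{Kal}, who asked whether the event $\{X_n\cdot\ell\to+\infty\}$ must have probability zero or one. Zerner and Merkl~\cite{ZM} solved Kalikow's problem in the plane, by an argument that relies on the direction $\ell$. The Liouville property itself follows from the entropy method~\cite{BC,BDKY} when the environment seen from the walker has an invariant law equivalent to $\P$, but no such law is available in general. To our knowledge, the question has remained open in the plane, even under uniform ellipticity. We answer it here. The following hypotheses are in force throughout.

\begin{assumption}\label{ass}
The environment has the following two properties.
\begin{itemize}
\item\textbf{Stationarity.} The law $\P$ is invariant under the translations of $\Z^2$.
\item\textbf{Ellipticity.} Almost surely, $\omega_x(e)>0$ for all $x$ and $e$.
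\end{itemize}
\end{assumption}

\begin{remark}\label{rem_transient}
By \emph{ellipticity} the chain is irreducible. If it is recurrent, every walk visits every site and bounded harmonic functions are constant, so Theorems~\ref{thm_stat} and~\ref{thm_iid} below hold trivially. Transience is a translation-invariant property of $\omega$. Conditioning on it preserves Assumption~\ref{ass}, and in the i.i.d.\ case it has probability $0$ or $1$. In proving these two theorems we therefore assume that $\omega$ is almost surely transient.
\end{remark}

\subsection*{Main results}

The first theorem requires no independence.

\begin{theoremI}\label{thm_stat}
For almost every $\omega$, the following holds:
\begin{itemize}
\item among three independent walks in $\omega$, with arbitrary starting points, almost surely at least two meet infinitely often, and
\item $\dim\mathcal H(\omega)\leq2$.
\end{itemize}
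Both bounds are optimal: there is an environment satisfying Assumption~\ref{ass} in which, almost surely, $\dim\mathcal H(\omega)=2$ and two independent walks can have disjoint ranges with positive probability.
\end{theoremI}

The key idea comes from the work of Garcia-Sanchez~\cite{GS}, who proved that a stationary planar forest with finite edge intensity has at most two one-ended components. In that proof, three components meeting a small box send three paths to the boundary of a large box, and planarity makes the \emph{middle} exit point determine the small box. The small box must be shielded from the other paths by finite pendant trees, which is why only one-ended components are counted. We run this count in the forest obtained from the walk by Wilson's algorithm. \emph{Ellipticity} lets us reroute the forest so that three trees meet at a single face of the lattice. No path can cross a face, so the count now applies to all the trees.

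What survives the count is the case of two interlaced trees, the \emph{corridor} regime studied in~\cite{GS}. The second theorem shows that independence excludes the corresponding behavior of the walk.

\begin{theoremI}\label{thm_iid}
Assume in addition that the vectors $(\omega_x)_{x\in\Z^2}$ are i.i.d. Then, for almost every $\omega$:
\begin{itemize}
\item two independent walks in $\omega$, with arbitrary starting points, almost surely meet infinitely often, and
\item every bounded harmonic function is constant.
\end{itemize}
\end{theoremI}

As in~\cite{ZM}, we use that two annealed walks are independent as long as they avoid each other, and that walks with different asymptotic behaviors do avoid each other. In~\cite{ZM} the two walks travel in opposite directions, and can be made to cross inside a slab. A general invariant event gives no information on the shape of the path. We replace the slab argument by a crossing estimate valid for arbitrary independent planar paths (Theorem~\ref{thm_cross}, Section~\ref{sec_iid}).

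\subsection*{Higher dimensions}

Theorem~\ref{thm_stat} is specific to low dimension. For $d\geq5$, the uniform spanning forest of $\Z^d$ has infinitely many trees, all one-ended~\cite{Pem,BLPS}. The construction of Section~\ref{sec_ex} turns it into a stationary elliptic environment with $\dim\mathcal H(\omega)=\infty$. Our arguments say nothing about the Liouville property of i.i.d.\ environments in dimension $d\geq3$.

\subsection*{An application}

Theorem~\ref{thm_iid} yields a general zero--one law, and shows that the walk forgets its starting point.

\begin{corollary}\label{cor}
Assume that the environment is i.i.d.
\begin{enumerate}
\item[(i)] Every invariant event that is also invariant under translations of the path has annealed probability $0$ or $1$.
\item[(ii)] For almost every $\omega$ and all $x,y$ with $|x-y|$ even,
\[\lim_{n\to\infty}\sum_{v\in\Z^2}\big|P^x_\omega(X_n=v)-P^y_\omega(X_n=v)\big|=0.\]
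\end{enumerate}
\end{corollary}

The event $\{X_n\cdot\ell\to+\infty\}$ gives back the theorem of~\cite{ZM}. It also follows that the set of limit points of $X_n/|X_n|$ is deterministic, and so is $\limsup_n n^{-\gamma}X_n\cdot\ell$ for each $\gamma>0$ and $\ell\in\R^2$.

\subsection*{Other related works}

The planar directional zero--one law was reproved in~\cite{Zer} and extended to bounded jumps in~\cite{Slo}. Stationary counterexamples to the directional law are built in~\cite{ZM,Zer,BZZ,Heil}. Theorem~\ref{thm_stat} shows that an elliptic planar counterexample never has more than two asymptotic behaviors in a given environment. Counting trifurcations goes back to Burton and Keane~\cite{BK}, and its combination with planarity and local modifications to Licea and Newman~\cite{LN}. For walks with steps $e_1$ and $e_2$ only, coalescence of coupled paths was used in~\cite{JRA} to prove extremality of polymer measures. The link between Wilson's algorithm~\cite{Wil} and intersections of walks is taken from~\cite{BLPS}. The link between intersections and the Liouville property on planar graphs is studied in~\cite{BCG}, whose zero--one argument for pairs of walks has an annealed counterpart in our proof of Theorem~\ref{thm_iid}.

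\subsection*{Structure of the paper}

Section~\ref{sec_trif} counts trifurcations and applies the count to Wilson's forest. Section~\ref{sec_der} derives the bounds of Theorem~\ref{thm_stat}, and Section~\ref{sec_ex} shows that they are attained. Section~\ref{sec_iid} proves Theorem~\ref{thm_iid} and Corollary~\ref{cor}. It uses the crossing estimate, which is established in Section~\ref{sec_cross}.

\section{Trifurcations}\label{sec_trif}

In this section we show that three independent walks cannot have pairwise disjoint ranges. We start with the planar count.

\begin{definition}[Oriented forests]
An \emph{oriented forest} is a map $\varphi:\Z^2\to\Z^2$ that sends each site to one of its neighbors and has no periodic point. The \emph{orbit} of $x$ is the infinite self-avoiding path $(\varphi^j(x))_{j\geq0}$. A face of the lattice is a \emph{trifurcation} if three of its corners have pairwise disjoint orbits.
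\end{definition}

\begin{proposition}\label{prop_count}
For every oriented forest and every $n\geq1$, the square $[0,n]^2$ contains at most $4n$ trifurcations. In particular, a stationary random oriented forest almost surely has no trifurcation.
\end{proposition}

\begin{proof}
Number the boundary sites of the square $1,\dots,4n$ in cyclic order. For each trifurcation $f$ in the square, choose three corners with disjoint orbits. Draw three \emph{arms}: each goes straight from the center of $f$ to one of these corners, and then follows its orbit until it first reaches the boundary. The arms are simple curves that share only their starting point. Denote their endpoints by $a(f)<b(f)<c(f)$. We claim that $f\mapsto b(f)$ is injective.

Let $f\neq f'$ be two trifurcations, and write $a,b,c$ and $a',b',c'$ for their endpoints. The arms of $f$ cut the square into three Jordan domains, each bounded by two arms and one of the boundary arcs
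\[[a,b],\qquad[b,c],\qquad[c,4n]\cup[1,a].\]
The center of $f'$ lies inside one of these domains. An arm of $f'$ can first touch an arm of $f$ only at a lattice site. From that site on the two arms follow the same orbit, and so they have the same endpoint. Hence the three arms of $f'$ stay in the closure of a single domain, and $a',b',c'$ belong to a single one of the three arcs. In the first case $b'<c'\leq b$, in the second $b'>a'\geq b$, and in the third $b'\notin(a,c)$. In all cases $b'\neq b$, which proves the claim and the bound.

For a stationary forest, let $p$ be the probability that a given face is a trifurcation. Taking expectations gives $pn^2\leq4n$ for all $n$, so $p=0$.
\end{proof}

We now attach a forest to the walk by cycle popping~\cite{Wil,BLPS}. The construction is standard. We give the details because the chain is not reversible and we need to modify the output.

Given $\omega$, let $(\xi_x^j)_{x\in\Z^2,\,j\geq1}$ be independent, with $\xi^j_x=x+e$ with probability $\omega_x(e)$. Denote their law by $S_\omega$. We view $\xi^j_x$ as the $j$-th arrow in a stack at $x$. For $m:\Z^2\to\Z_+$, the arrows $\xi_x^j$ with $j\leq m(x)$ are called \emph{popped}, and the \emph{visible} arrows define the map $\varphi_m(x):=\xi_x^{m(x)+1}$.

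\begin{definition}[Stable functions]
The function $m$ is \emph{balanced} if each site $y$ is the target of exactly $m(y)$ popped arrows. It is \emph{stable} if, in addition, $\varphi_m$ is an oriented forest. \emph{Popping} a cycle $C$ of $\varphi_m$ means replacing $m$ by $m+\mathbf 1_C$.
\end{definition}

Balance is preserved by popping cycles and by finite pointwise limits.

\begin{lemma}\label{lem_least}
Let $m\leq m'$, with $m$ balanced and $m'$ stable. If $C$ is a cycle of $\varphi_m$, then $m+\mathbf 1_C\leq m'$.
\end{lemma}

\begin{proof}
Let $x\in C$ satisfy $m(x)<m'(x)$, and set $y:=\varphi_m(x)$. The arrow $\xi_x^{m(x)+1}$ points to $y$ and is popped for $m'$ but not for $m$. By balance, $m(y)<m'(y)$. Thus either $m<m'$ on all of $C$, or $m=m'$ on all of $C$. The second case would make $C$ a cycle of $\varphi_{m'}$.
\end{proof}

\begin{proposition}\label{prop_wilson}
Let $\omega$ be elliptic and transient. Then $S_\omega$-almost surely there is a least stable function $m_*$. The forest $\varphi:=\varphi_{m_*}$ has the following properties.
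\begin{enumerate}
\item[(i)] If independent walks from $x_1,x_2,x_3$ have pairwise disjoint ranges with positive probability, then the orbits of $x_1,x_2,x_3$ are pairwise disjoint with positive probability.
\item[(ii)] Let $\psi$ be an oriented forest that agrees with $\varphi$ outside a finite set $\Lambda$. If $\xi_x^{m_*(x)+1}$ is replaced by $\psi(x)$ for each $x\in\Lambda$, then $m_*$ is still the least stable function, and the forest becomes $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enumerate $\Z^2$ as $x_1,x_2,\dots$, and start with $m=0$ and no frozen site. At stage $i$, follow the visible arrows from $x_i$ and pop each cycle as soon as it is closed. Stop on reaching a frozen site, if this ever happens. Every step reads an arrow that has not been read before. Given the earlier stages, the trajectory is therefore a walk in $\omega$ stopped on the frozen set.

By transience, each site is popped finitely often during the stage. The arrows that are read in this stage and never popped form the loop-erasure of the trajectory. This is a self-avoiding path from $x_i$ that either ends on the frozen set or is infinite. Freeze its sites and go to the next stage.

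Frozen sites are never popped again, and $x_i$ is frozen after stage $i$. The procedure therefore converges to a finite balanced function $m_*$. No stage creates a cycle among the frozen sites, so $m_*$ is stable. By Lemma~\ref{lem_least}, any stable function dominates $m$ throughout the procedure, and hence dominates $m_*$. In particular, $m_*$ does not depend on the enumeration.

For (i), begin the enumeration with $x_1,x_2,x_3$, and realize the first three stages by stopping three independent walks. If their ranges are pairwise disjoint, none of them is stopped, and each orbit is contained in the corresponding range.

For (ii), the popped arrows are unchanged, so $m_*$ is stable for the new stacks and has forest $\psi$. The cycles popped by the procedure consist of these unchanged arrows, so they can be popped in the same order in the new stacks. Lemma~\ref{lem_least} shows again that every stable function dominates $m_*$.
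\end{proof}

The definition of the least stable function commutes with translations. Under $\E[S_\omega]$, the forest $\varphi$ is therefore stationary, and Proposition~\ref{prop_count} applies to it.

\begin{proposition}\label{prop_three}
For almost every $\omega$ and all $x_1,x_2,x_3$, independent walks in $\omega$ started at these sites have pairwise disjoint ranges with probability zero.
\end{proposition}

\begin{proof}
Fix an elliptic transient $\omega$ for which the conclusion fails. We show that $\varphi$ has a trifurcation with positive $S_\omega$-probability. By Proposition~\ref{prop_count}, the set of such $\omega$ is null.

By Proposition~\ref{prop_wilson}(i), with positive probability there are three pairwise disjoint orbits. On this event, choose $k\geq1$ such that $\Lambda:=[-k,k]^2\cap\Z^2$ meets all three. Let $v_1,v_2,v_3$ be their last sites in $\Lambda$. These are distinct sites of the boundary cycle of $\Lambda$.

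Split this cycle into three disjoint arcs $I_1,I_2,I_3$ with $v_i\in I_i$. Label them so that $I_1$ contains a site $v$ that is not a corner of $\Lambda$. Define $\psi$ as follows:
\begin{itemize}
\item $\psi=\varphi$ outside $\Lambda$ and at $v_1,v_2,v_3$;
\item every other site of $I_i$ is sent one step along $I_i$ towards $v_i$;
\item the interior sites of $\Lambda$ are directed towards $v$, along a spanning tree of the connected set formed by these sites and $v$.
\end{itemize}
A $\psi$-orbit that enters $\Lambda$ reaches some $v_i$. It then follows the $\varphi$-orbit of $v_i$, which never returns to $\Lambda$. All other $\psi$-orbits are $\varphi$-orbits, so $\psi$ is an oriented forest.

Some boundary edge joins $I_2$ to $I_3$, and the face of $\Lambda$ containing this edge has an interior corner. Three corners of that face thus lead to $v_2$, $v_3$ and $v_1$ respectively. Their orbits are pairwise disjoint, so the face is a trifurcation of $\psi$.

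There are countably many possible values of $k$ and of the restrictions of $m_*$, $\varphi$ and $\psi$ to $\Lambda$. They are therefore constant on some event of positive probability. On that event, the replacement in Proposition~\ref{prop_wilson}(ii) changes a fixed finite set of arrows from fixed values to fixed values. This multiplies the probability of the event by a finite product of ratios of transition probabilities, which is positive by \emph{ellipticity}. On the resulting event, the forest has a trifurcation.
\end{proof}

\section{Derivation of the stationary bounds}\label{sec_der}

Two standard lemmas turn Proposition~\ref{prop_three} into the bounds of Theorem~\ref{thm_stat}. Both are used again in Section~\ref{sec_iid}.

\begin{lemma}\label{lem_restart}
Consider independent walks in transient environments $\omega^1,\dots,\omega^k$, not necessarily distinct. Suppose that with positive probability no two of them meet infinitely often. Then, for some choice of starting points, their ranges are pairwise disjoint with positive probability.
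\end{lemma}

\begin{proof}
On the given event, finitely many sites are visited by more than one walk, and each of them is visited finitely often. So for some deterministic $n$, with positive probability the ranges after time $n$ are pairwise disjoint. Apply the Markov property at time $n$.
\end{proof}

For an invariant event $A$, write $h_A(x):=P^x_\omega(A)$. This function is harmonic and nonnegative, so by \emph{ellipticity} it vanishes everywhere or nowhere. L\'evy's zero--one law gives
\begin{equation}\label{eq_levy}
h_A(X_n)\longrightarrow\mathbf 1_A\qquad P^x_\omega\text{-almost surely.}
\end{equation}

\begin{lemma}\label{lem_harm}
Let $\omega$ be elliptic and let $k\geq2$. Then $\dim\mathcal H(\omega)\geq k$ if and only if there are $k$ disjoint invariant events of positive $P^0_\omega$-probability. In that case, with positive probability, no two of $k$ independent walks from $0$ meet infinitely often.
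\end{lemma}

\begin{proof}
For $h\in\mathcal H(\omega)$, the bounded martingale $h(X_n)$ converges to a random variable that is measurable with respect to the invariant $\sigma$-field. Its mean under $P^x_\omega$ is $h(x)$. The invariant null events are the same for all starting points, so this limit, viewed under $P^0_\omega$, determines $h$. Conversely, by the Markov property and L\'evy's theorem, every bounded invariant variable arises in this way. Thus $\mathcal H(\omega)$ is isomorphic to the space $L^\infty$ of the invariant $\sigma$-field under $P^0_\omega$, which gives the equivalence.

If $A_1,\dots,A_k$ are disjoint, then so are the sets $\{h_{A_i}>1/2\}$. By~\eqref{eq_levy}, a walk in $A_i$ almost surely visits only finitely many sites outside $\{h_{A_i}>1/2\}$. With positive probability the $i$-th walk belongs to $A_i$ for each $i$, and then no two walks meet infinitely often.
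\end{proof}

\begin{proof}[Proof of the bounds in Theorem~\ref{thm_stat}]
The first bound follows from Proposition~\ref{prop_three} and Lemma~\ref{lem_restart}. The second follows from the first and Lemma~\ref{lem_harm} with $k=3$.
\end{proof}

\section{Examples}\label{sec_ex}

We show that Theorem~\ref{thm_stat} is optimal. The idea of making the walk follow two interlaced trees is due to Zerner and Merkl~\cite{ZM}. We apply it to the pair of trees used in~\cite{GS}.

The uniform spanning tree of $\Z^2$ and its planar dual are almost surely one-ended spanning trees~\cite{Pem,BLPS}. Dilate the picture by a factor $2$, so that their vertex sets become $2\Z^2$ and $(1,1)+2\Z^2$. Each remaining site of $\Z^2$ is the midpoint of an edge of exactly one of the two trees. After an independent uniform shift in $\{0,1\}^2$, we obtain a stationary partition of $\Z^2$ into two one-ended trees.

Let $\varphi(x)$ be the neighbor of $x$ in the direction of the end of its tree. Let $s(x)\geq1$ be the number of sites whose orbit contains $x$, which is finite because the trees are one-ended. Set
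\[\omega_x(\varphi(x)-x):=1-2^{-s(x)-1},\]
and share the remaining mass equally among the three other directions. This environment satisfies Assumption~\ref{ass}.

Since $s$ is strictly increasing along orbits, a walk follows the orbit of its starting point forever with probability at least $1-\sum_{j\geq1}2^{-j-1}=1/2$. Two walks started in different trees therefore have disjoint ranges with probability at least $1/4$. For each of the two trees, the invariant event that the walk eventually stays in that tree has positive probability. Lemma~\ref{lem_harm} gives $\dim\mathcal H(\omega)\geq2$, and the proof of Theorem~\ref{thm_stat} is complete.

\section{Independent environments}\label{sec_iid}

We now assume that the environment is i.i.d., and transient as in Remark~\ref{rem_transient}. The main step is to prove that invariant events are trivial under the annealed law. If one were not, Theorem~\ref{thm_stat} would leave exactly two types of paths. We show that two independent annealed walks of different types, started far apart, are unlikely to come close to each other. In the plane this is impossible. Annealed triviality then gives a zero--one law for the intersections of two walks, and Proposition~\ref{prop_three} decides which value occurs.

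We compare walks in a common environment with walks in independent environments. Write
\[Q^{x_1,\dots,x_k}:=\E\big[P^{x_1}_\omega\otimes\dots\otimes P^{x_k}_\omega\big].\]

\begin{lemma}\label{lem_dec}
The measures $Q^{x_1,\dots,x_k}$ and $P^{x_1}\otimes\dots\otimes P^{x_k}$ have the same restriction to the event $D$ that the $k$ ranges are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $D_n$ be the event that the ranges up to time $n$ are pairwise disjoint. The probability in $\omega$ of a finite path depends only on the environment along that path. By independence, the two measures agree on $C\cap D_n$ whenever $C$ depends only on the first $n$ steps. Fix a cylinder event $C$ and let $n\to\infty$. Since $D_n$ decreases to $D$, the measures agree on $C\cap D$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem_null}
Let $A$ be an invariant event. Either almost surely $h_A=0$ everywhere, or almost surely $h_A>0$ everywhere.
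\end{lemma}

\begin{proof}
By transience we may assume that $A\subset\{|X_n|\to\infty\}$. Suppose that $h_A>0$ in an elliptic environment $\omega$, and let $\Lambda$ be finite. The Markov property at a large time gives a site $y$ with
\[P^y_\omega(A\cap\{\Ran(X)\cap\Lambda=\emptyset\})>0.\]
This probability does not depend on the environment in $\Lambda$. Hence $\{h_A>0\}$ is a tail event on the space of elliptic environments, and Kolmogorov's zero--one law applies.
\end{proof}

In the first case we call $A$ \emph{null}. This is equivalent to $P^x(A)=0$ for one site $x$, and also for all $x$. In particular, translates of null events are null.

\begin{proposition}\label{prop_avoid}
Suppose that neither the invariant event $A$ nor its complement $B$ is null. Then, up to null events, $A$ and $B$ are preserved by the translations of $2\Z^2$. Moreover, as $|z|\to\infty$ in $2\Z^2$,
\begin{equation}\label{eq_near}
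P^0\otimes P^z\big(X\in A,\ Y\in B,\ \dist(\Ran(X),\Ran(Y))\leq2\big)\longrightarrow0.
\end{equation}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm_stat} and Lemmas~\ref{lem_harm} and~\ref{lem_null}, there are no three disjoint non-null invariant events. Up to null events, a translation by $u\in\Z^2$ therefore either preserves $A$ and $B$ or exchanges them. In both cases the translation by $2u$ preserves them.

Set $h:=h_A$. Almost surely $0<h<1$ everywhere. For $z\in2\Z^2$, the variable $h(x+z)$ is obtained from $h(x)$ by translating the environment. In the rest of the proof, $z$ ranges over $2\Z^2$.

\emph{Step 1: a distant site is unlikely to be visited.} We claim that
\begin{equation}\label{eq_hit}
P^0(y\in\Ran(X))\longrightarrow0\qquad\text{as }|y|\to\infty.
\end{equation}
Fix $\varepsilon>0$. The law of $h(y)$ depends only on $y$ modulo $2\Z^2$. So there is $\delta>0$ such that $\P(h(y)\notin[\delta,1-\delta])\leq\varepsilon$ for all $y$. By~\eqref{eq_levy}, the set $V$ of visited sites at which $h\in[\delta,1-\delta]$ is almost surely finite. Under the joint law of $(\omega,X)$, the probability that $y\in V$ thus tends to $0$. The upper limit in~\eqref{eq_hit} is then at most $\varepsilon$, which proves the claim.

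\emph{Step 2: the walks are unlikely to meet.} Let $M$ be the event $\{\Ran(X)\cap\Ran(Y)\neq\emptyset\}$. First take $X$ from $0$ and $Y$ from $z$ in a common environment, and set
\[U:=\Ran(X)\cap\{h\leq1/2\},\qquad U':=\Ran(Y)\cap\{h>1/2\}.\]
By~\eqref{eq_levy}, $U$ is finite on $\{X\in A\}$ and $U'$ is finite on $\{Y\in B\}$. Given $\varepsilon>0$, we can therefore choose $r$, independent of $z$, with the following property. Outside an event of probability $\varepsilon$, if $X\in A$ and $Y\in B$, then all sites of $U$ are within distance $r$ of $0$, and all sites of $U'$ are within distance $r$ of $z$.

Every common site of the two walks belongs to $U\cup U'$. A meeting then forces $Y$ to come within distance $r$ of $0$, or $X$ to come within distance $r$ of $z$. By~\eqref{eq_hit} and \emph{stationarity}, both events have vanishing probability as $|z|\to\infty$. Hence
\begin{equation}\label{eq_common}
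Q^{0,z}(X\in A,\ Y\in B,\ M)\longrightarrow0.
\end{equation}
Since an i.i.d.\ field is mixing,
\[Q^{0,z}(X\in A,\ Y\in B)=\E[h(0)(1-h(z))]\longrightarrow P^0(A)P^0(B),\]
and the limit equals $P^0\otimes P^z(X\in A,\ Y\in B)$ for every $z$. By Lemma~\ref{lem_dec}, the two measures give the same mass to $\{X\in A,\ Y\in B\}\setminus M$. Subtracting and using~\eqref{eq_common}, we get
\begin{equation}\label{eq_indep}
P^0\otimes P^z(X\in A,\ Y\in B,\ M)\longrightarrow0.
\end{equation}

\emph{Step 3: the walks are unlikely to come close.} Let $\kappa:=\min_e\E[\omega_0(e)]>0$ and fix $\varepsilon>0$. Choose $T$ and an event $C$, depending only on the first $T$ steps, such that $P^0(B\triangle C)\leq\varepsilon$. Its translate $C_z$ by $z$ satisfies $P^z(B\triangle C_z)\leq\varepsilon$.

Let $F\subset\Z^2$ be a non-empty deterministic set with $\dist(z,F)>T+2$. Let $\sigma$ be the first time at which $\dist(Y_\sigma,F)\leq2$, so that $\sigma>T$. On $\{\sigma<\infty\}$, take a shortest path from $Y_\sigma$ to $F$. It has at most two steps, and none of its sites was visited before time $\sigma$. Under $P^z$, given the trajectory up to time $\sigma$, the environment at these sites still has its original product law. The walk therefore follows this path with conditional probability at least $\kappa^2$. This gives
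\[P^z(C_z,\ \sigma<\infty)\leq\kappa^{-2}P^z(C_z,\ \Ran(Y)\cap F\neq\emptyset).\]
Apply this with $F=\Ran(X)$, where $X$ is independent of $Y$. The probability in~\eqref{eq_near} is at most
\[\varepsilon+P^0\big(\dist(z,\Ran(X))\leq T+2\big)+\kappa^{-2}\Big[\varepsilon+P^0\otimes P^z(X\in A,\ Y\in B,\ M)\Big].\]
By~\eqref{eq_hit} and~\eqref{eq_indep}, its upper limit is at most $(1+\kappa^{-2})\varepsilon$. Since $\varepsilon$ is arbitrary, \eqref{eq_near} follows.
\end{proof}

The next theorem shows that~\eqref{eq_near} cannot hold. It makes no assumption on the laws of the two paths, and is proved in Section~\ref{sec_cross}.

\begin{theoremI}[Planar crossing]\label{thm_cross}
Let $\alpha$ and $\beta$ be independent random nearest-neighbor paths in $\Z^2$, started at $0$, whose ranges are almost surely infinite. Then
\[\limsup_{|z|\to\infty}\ \Pr\big[\Ran(\alpha)\cap(z+\Ran(\beta))\neq\emptyset\big]\geq\frac1{3360}.\]
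\end{theoremI}

\begin{proposition}\label{prop_trivial}
For every invariant event $A$, either $A$ or its complement is null.
\end{proposition}

\begin{proof}
Suppose not, and let $B$ be the complement of $A$. Apply Theorem~\ref{thm_cross} to independent paths $\alpha$ and $\beta$ with laws $P^0(\,\cdot\mid A)$ and $P^0(\,\cdot\mid B)$. Every site is within distance $2$ of $2\Z^2$. So along some sequence $z\to\infty$ in $2\Z^2$, the probability that
\[\dist(\Ran(\alpha),z+\Ran(\beta))\leq2\]
stays bounded away from $0$. For such $z$, the path $z+\beta$ has law $P^z(\,\cdot\mid B)$, and $P^z(B)=P^0(B)>0$. This contradicts~\eqref{eq_near}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_iid}]
Let $E$ be the set of pairs of paths that do not meet infinitely often. For each path $Y$, the section $E_Y:=\{X:(X,Y)\in E\}$ is an invariant event. By Proposition~\ref{prop_trivial}, $P^x(E_Y)$ equals $0$ or $1$ and does not depend on $x$. The set $\{Y:P^0(E_Y)=1\}$ is also an invariant event, so the same proposition applies to it. By Fubini's theorem, there is $p\in\{0,1\}$ such that
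\[P^x\otimes P^y(E)=p\qquad\text{for all }x,y.\]

Suppose that $p=1$. Then, almost surely, no two of three walks in three independent environments meet infinitely often. Apply Lemma~\ref{lem_restart} conditionally on the environments. As there are countably many triples of sites, we find deterministic $x_1,x_2,x_3$ such that the three ranges are pairwise disjoint with positive probability under $P^{x_1}\otimes P^{x_2}\otimes P^{x_3}$. By Lemma~\ref{lem_dec}, the same is true under $Q^{x_1,x_2,x_3}$. This contradicts Proposition~\ref{prop_three}.

Hence $p=0$. In particular, for all $x,y$, two ranges are disjoint with probability zero under $P^x\otimes P^y$, and therefore also under $Q^{x,y}$ by Lemma~\ref{lem_dec}. So for almost every $\omega$, two independent walks in $\omega$ almost surely intersect, whatever their starting points. By Lemma~\ref{lem_restart}, they almost surely meet infinitely often. Lemma~\ref{lem_harm} with $k=2$ then gives $\dim\mathcal H(\omega)=1$.
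\end{proof}

We finish with the corollary, for which transience is no longer assumed. Part (ii) combines Mineka's coupling~\cite{Min} with the usual proof of the zero--two law~\cite{Der}.

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) By Theorem~\ref{thm_iid}, the function $h_A$ is almost surely constant, and by~\eqref{eq_levy} its value is $0$ or $1$. If $A$ is translation invariant, this value is a translation-invariant function of $\omega$. It is deterministic by ergodicity.

(ii) Let $K$ be the transition operator in $\omega$. We first show that, almost surely, for every $x$,
\begin{equation}\label{eq_shift}
\sum_v|K^{n+2}(x,v)-K^n(x,v)|\longrightarrow0.
\end{equation}
Partition $\Z^2$ into the dominoes $\{u,u+e_1\}$ with $u\cdot e_1$ even. The $i$-th sojourn of the walk in a domino consists of some number $G_i$ of round trips from the entry site, followed by an exit, either directly or through the other site. Call \emph{skeleton} the path with these round trips deleted. Given $\omega$ and the skeleton, the $G_i$ are independent, and $G_i=j$ with probability $(1-q_i)q_i^j$. Here $q_i=\omega_u(e_1)\omega_{u+e_1}(-e_1)$ for the domino in question.

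The walk enters infinitely many different dominoes. Under the annealed law, the values of $q$ on the successive new dominoes are i.i.d.\ in $(0,1)$. Hence $\sum_iq_i(1-q_i)=\infty$ almost surely.

Couple two walks $X,X'$ from $x$ with the same skeleton as follows. Let $(G_i,G_i')$ equal $(0,1)$ and $(1,0)$ with probability $q_i(1-q_i)$ each, and let $G_i=G_i'$ otherwise. The partial sums of $G_i'-G_i$ form a time-changed simple random walk that moves infinitely often, so they reach $1$. From then on take $G_i'=G_i$. We obtain $X'_{n+2}=X_n$ for all large $n$, which proves~\eqref{eq_shift}.

The sum in (ii) is nonincreasing in $n$. Suppose that its limit is $c>0$. Choose functions $f_n$ with $|f_n|\leq1$ and $K^{2n}f_n(x)-K^{2n}f_n(y)\geq c$. Let $g$ be a subsequential pointwise limit of $K^{2n}f_n$. By~\eqref{eq_shift}, $K^2g=g$. The function equal to $g$ on the sites with the parity of $x$, and to $Kg$ on the other sites, is bounded and harmonic. Its values at $x$ and $y$ differ by at least $c$, which contradicts Theorem~\ref{thm_iid}.
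\end{proof}

\section{Proof of the planar crossing theorem}\label{sec_cross}

In this section we identify a path with its range. Replacing $\beta$ by $-\beta$, we must show that
\begin{equation}\label{eq_goal}
\limsup_{|z|\to\infty}\Pr[z\in\alpha+\beta]\geq\frac1{3360},
\end{equation}
where $\alpha+\beta$ is the sumset. We will find large deterministic rectangles of which $\alpha+\beta$ covers a fixed fraction on average. Planarity enters through the following lemma.

\begin{lemma}\label{lem_sum}
Let $\gamma$ and $\gamma'$ be nearest-neighbor paths from $0$ to $a$ and from $0$ to $b$ respectively. Then $\#(\gamma+\gamma')\geq|\det(a,b)|$.
\end{lemma}

\begin{proof}
Assume that $\det(a,b)\neq0$, and fix $z\in\Z^2$. The set $\gamma+\Z a$ is the range of a bi-infinite lattice path that stays at bounded distance from the line $\R a$ and runs from one end of it to the other. The same holds for $z-\gamma'+\Z b$ and the line $\R b$. In a large parallelogram centered at $0$ with sides parallel to $a$ and $b$, one path joins two opposite sides and the other joins the two remaining sides. They must therefore cross, and being lattice paths they share a site. This means that $z\in\gamma+\gamma'+\Z a+\Z b$. Thus $\gamma+\gamma'$ meets each of the $|\det(a,b)|$ cosets of $\Z a+\Z b$ in $\Z^2$.
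\end{proof}

Fix $L\geq1$. Let $\|\cdot\|$ be the Euclidean norm, and let $\Delta$ be the closed disc of radius $2L$ centered at $0$. Denote by $\alpha_L$ and $\beta_L$ the paths stopped at their first sites of norm at least $L$, and call these sites $a$ and $b$. Both stopped paths lie in $\Delta$. For $u\neq0$ and $w>0$, define the strip
\[S(u,w):=\{x\in\R^2:|\det(u,x)|\leq w\|u\|\}.\]
It consists of the points within Euclidean distance $w$ of the line $\R u$.

\begin{lemma}\label{lem_strip}
If $v\in S(u,w)$ and $\|v\|\geq L$, then $S(v,w')\cap\Delta\subset S(u,w'+2w)$ for every $w'>0$.
\end{lemma}

\begin{proof}
Write a point of $S(v,w')\cap\Delta$ as $tv+y$ with $y$ orthogonal to $v$. Then $|t|\leq2$ and $\|y\|\leq w'$. Its distance to $\R u$ is at most $|t|w+\|y\|\leq2w+w'$.
\end{proof}

Call a width $w\in\{1,2,4,\dots\}$ \emph{admissible} if, for some deterministic $u\neq0$,
\[\Pr[\alpha_L\subset S(u,w)]\geq\tfrac12\qquad\text{and}\qquad\Pr[\beta_L\subset S(u,w)]\geq\tfrac12.\]
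Every such $w\geq2L$ is admissible. From now on, $w$ is the smallest admissible width, $u$ is a corresponding vector, and
\[\Sigma:=\Delta\cap S(u,3w).\]

\begin{proposition}\label{prop_cover}
We have $\sum_{z\in(\Sigma+\Sigma)\cap\Z^2}\Pr[z\in\alpha+\beta]\geq Lw/24$.
\end{proposition}

\begin{proof}
Suppose first that $w=1$. With probability at least $1/2$, the path $\alpha_L$ lies in $\Sigma\subset\Sigma+\Sigma$. It has at least $L$ sites, all of which belong to $\alpha+\beta$. The bound follows.

Now let $w\geq2$, so that $w/2$ is not admissible. By Lemma~\ref{lem_sum}, it suffices to find an event of probability at least $1/4$ on which $\alpha$ and $\beta$ have initial segments contained in $\Sigma$ whose endpoints have determinant at least $Lw/6$ in absolute value. We distinguish two cases.

\emph{Case 1: $\Pr[\beta_L\subset S(v,w/6)]<1/2$ for every $v\in S(u,w)$ with $\|v\|\geq L$.} Condition on $\alpha$ and use independence. With probability at least $1/4$,
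\[\alpha_L\subset S(u,w)\qquad\text{and}\qquad\beta_L\not\subset S(a,w/6).\]
On this event, stop $\beta$ at its first site $b'$ outside $S(a,w/6)$. Then $|\det(a,b')|>Lw/6$. The stopped path lies in $S(a,w/6+1)\cap\Delta$. By Lemma~\ref{lem_strip} and $w/6+1\leq w$, this set is contained in $\Sigma$. The path $\alpha_L$ is contained in $\Sigma$ as well.

\emph{Case 2: $\Pr[\beta_L\subset S(v,w/6)]\geq1/2$ for some $v\in S(u,w)$ with $\|v\|\geq L$.} Since $w/2$ is not admissible, $\Pr[\alpha_L\subset S(v,w/2)]<1/2$. By independence, with probability at least $1/4$,
\[\beta_L\subset S(v,w/6)\qquad\text{and}\qquad\alpha_L\not\subset S(v,w/2).\]
On this event, stop $\alpha$ at its first site $a'$ outside $S(v,w/2)$. As $b\in S(v,w/6)$, Lemma~\ref{lem_strip} gives $S(b,w/6)\cap\Delta\subset S(v,w/2)$. Hence $a'\notin S(b,w/6)$, and so $|\det(a',b)|>Lw/6$. Since $w/2+1\leq w$, both $\beta_L$ and the stopped path lie in $S(v,w)\cap\Delta$. This set is contained in $\Sigma$, again by Lemma~\ref{lem_strip}.
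\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cross}]
The set $\Sigma+\Sigma$ is contained in a rectangle with sides $8L$ and $12w$. It therefore has at most $(8L+2)(12w+2)\leq140Lw$ lattice points. Let $c$ be any number larger than the upper limit in~\eqref{eq_goal}. Only a finite number $N$ of sites $z$ satisfy $\Pr[z\in\alpha+\beta]>c$, and $N$ does not depend on $L$. Proposition~\ref{prop_cover} gives
\[\frac{Lw}{24}\leq N+140\,c\,Lw.\]
Divide by $Lw\geq L$ and let $L\to\infty$. We get $c\geq1/3360$, which proves~\eqref{eq_goal}.
\end{proof}

\end{document}
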